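\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}{Definition}

\title{Unitary designs in logarithmic depth\\ from any universal gate set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent\textbf{Abstract.}
Random circuit experiments use a fixed entangling gate and a few single-qubit
gates. It has been open whether such circuits approach Haar measure in
logarithmic depth, even in the weak sense of anticoncentration. We prove that
they do. For any universal gate set closed under inverses, or any entangling
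gate combined with such a set of single-site gates, and for any layout which is
connected over a bounded number of layers, depth $O(\log(n/\varepsilon))$ gives
a unitary $t$-design with relative error $\varepsilon$, for every fixed $t$.
The proof compares the circuit with a chain whose local dimension is a free
parameter, and studies that chain in a version of the rearranged Hadamard basis
of Ayyer and Strehl.

\medskip\noindent\textbf{R\'esum\'e.}
Les exp\'eriences sur les circuits al\'eatoires utilisent une porte intricante
fixe et quelques portes \`a un qubit. Nous montrons que de tels circuits
forment, pour tout $t$ fix\'e, un $t$-design unitaire d'erreur relative
$\varepsilon$ en profondeur $O(\log(n/\varepsilon))$. Le r\'esultat vaut pour
tout jeu de portes universel stable par inversion et toute architecture connexe
sur un nombre born\'e de couches. La preuve compare le circuit \`a une
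cha\^ine de dimension locale arbitraire, \'etudi\'ee dans une variante de la
base de Hadamard r\'earrang\'ee d'Ayyer et Strehl.
\end{abstract}

\section{Introduction}\label{sec:intro}

How deep must a random quantum circuit on $n$ sites be before its low moments
resemble those of a Haar random unitary? An ensemble that reproduces the first
$t$ moments is called a $t$-design. For $t=2$ this implies anticoncentration of
the output probabilities, an ingredient of the hardness arguments behind random
circuit sampling \cite{arute,dhb}. Brand\~ao, Harrow and Horodecki \cite{bhh}
showed that linear depth suffices on a line. Their bound was extended to general
layouts in \cite{belkin}, and its dependence on $t$ was improved in
\cite{chen,bh}. Harrow and Mehraban \cite{hm} obtained depth $O(n^{1/D})$ for
certain $D$-dimensional circuits.

Logarithmic depth first appeared for anticoncentration. With Haar random gates
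it suffices on a line \cite{bcg,dhb}. Dalzell, Hunter-Jones and Brand\~ao
\cite{dhb} showed that it is necessary in every layout, and conjectured that
$O(n\log n)$ gates suffice in every regularly connected one. Designs of
logarithmic depth were then built in \cite{shh,ll} by gluing large random
patches; see \cite{lh} for a recent refinement. For circuits without this patch
structure there are state $2$-designs on the line \cite{hhrh}, designs with
additive error in polylogarithmic depth \cite{lar}, and numerical evidence for
more \cite{bac}.

The gates used in experiments are far from Haar random. Google's Sycamore
circuits \cite{arute}, for instance, combine a fixed two-qubit gate with three
single-qubit gates. The methods of \cite{dhb,hhrh} need invariance under
single-site unitaries and a spin model with nonnegative weights, and such gate
sets need have neither. Yada, Suzuki, Mitsuhashi and Yoshioka \cite{yada}
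transferred the bounds that come from spectral gaps to general gate sets. This
gives linear depth for ordinary circuits and logarithmic depth for patch
circuits. For ordinary circuits over a general gate set we know of no
logarithmic bound, even for anticoncentration on a line.

We prove such a bound for designs with relative error, in every geometry and for
every fixed $t$. The starting point is the solution of the asymmetric
annihilation process by Ayyer and Strehl \cite{as}. They added parameters to the
model and passed to the Hadamard basis, rearranged by partial sums. In that basis
the generator is triangular and its whole spectrum is visible. The second moment
of a random circuit on a line is also an annihilation process, and the same
change of basis applies. We extend it from $\mathbb{Z}_2$ to the symmetric group
$S_t$, with the local dimension as the added parameter. Since the whole spectrum
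is then under control, and not only the gap, the result can be carried over to
other gates.

Sec.~\ref{sec:mod} describes the circuits, and Sec.~\ref{sec:alg} collects the
standard facts we need. Sec.~\ref{sec:spec} contains the theorem and its proof.
The last section discusses the scope of the method.

\section{The model}\label{sec:mod}

There are $n\ge2$ sites of dimension $q\ge2$. A \emph{layout} of depth $T$ is a
sequence $\mu_1,\dots,\mu_T$ of matchings of the sites, with each pair ordered.
It is \emph{$r$-connected} if the union of any $r$ consecutive matchings is a
connected graph on all $n$ sites. Brickwork layouts in any dimension are
examples. No periodicity is assumed.

Fix probability measures $\nu_1$ on $U(q)$ and $\nu_2$ on $U(q^2)$. The circuit is
\[
U=R_TV_TR_{T-1}\cdots R_1V_1R_0,
\]
where all gates are independent and
\begin{itemize}
\item $R_s$ applies a gate with law $\nu_1$ to every site;
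\item $V_s$ applies a gate with law $\nu_2$ to every pair of $\mu_s$.
\end{itemize}

Call a measure $\nu$ on $U(d)$ \emph{universal} if the elements $u^{-1}v$, with
$u,v\in\operatorname{supp}\nu$, generate a dense subgroup of $PU(d)$. This holds
when the support is a universal gate set which contains the identity. It also
holds when the support is a universal gate set closed under inverses, because the
connected group $PU(d)$ has no closed subgroup of index two. A two-site gate is
\emph{entangling} if it is neither a product gate nor a product gate times the
swap.

\begin{defn}
The pair $(\nu_1,\nu_2)$ is \emph{admissible} if one of the following holds.
\begin{itemize}
\item[(A)] $\nu_2$ is universal, and $\nu_1$ is arbitrary.
\item[(B)] $\nu_1$ is universal, and $\operatorname{supp}\nu_2$ contains an
entangling gate.
\end{itemize}
\end{defn}

In (A) the single-site gates may be absent. In (B) the two-site gate may be
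deterministic, for example CNOT, CZ or iSWAP. Admissibility is preserved when all
gates are inverted, since the elements $uv^{-1}$ generate a conjugate of the group
generated by the $u^{-1}v$.

The Sycamore set $\{\sqrt X,\sqrt Y,\sqrt W\}$, with $W=(X+Y)/\sqrt2$, is
universal in this sense. In $PU(2)=SO(3)$, the element $\sqrt X^{-1}\sqrt W$ is a
rotation about $(1-\sqrt2,1,-1)$ with trace $\frac12+\sqrt2$. This trace is not an
algebraic integer, so the rotation has infinite order. The element
$\sqrt X^{-1}\sqrt Y$ is a rotation by $2\pi/3$ about $(-1,1,-1)$, and it moves the
first axis. The two therefore generate a dense subgroup.

\section{Algebraic properties of the model}\label{sec:alg}

Fix $t\ge1$. Let $\cA$ be the algebra of operators on $t$ copies of the system,
a space of dimension $D=q^{nt}$. We write $\tau$ for the normalized trace, and put
\[
\langle X,Y\rangle=\tau(X^\dagger Y),\qquad
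\|X\|_p=\tau(|X|^p)^{1/p},\qquad \|X\|=\|X\|_2 .
\]
The \emph{moment operator} of a random unitary $U$ is the map
$\Phi(X)=\EE\,U^{\otimes t}XU^{\dagger\otimes t}$ on $\cA$. We write $P_\Omega$ for
the moment operator of a Haar random unitary on a set $\Omega$ of sites, and $P$
when $\Omega$ contains all sites. For a map on the Hilbert space $\cA$ we denote
by $\|\cdot\|_{(p)}$ the $\ell^p$ norm of its singular values.

\begin{defn}
$U$ is a \emph{$t$-design with relative error $\varepsilon$} if
$\Phi-(1-\varepsilon)P$ and $(1+\varepsilon)P-\Phi$ are completely positive.
\end{defn}

We use the following standard facts.
\begin{itemize}
\item[(F1)] A moment operator is a contraction in every norm $\|\cdot\|_p$.
If $U$ acts within $\Omega$, then $\Phi P_\Omega=P_\Omega\Phi=P_\Omega$.

\item[(F2)] $P_\Omega$ is the orthogonal projection onto the span of the operators
$\pi(g)\otimes Y$. Here $\pi(g)$, for $g\in S_t$, permutes the $t$ copies of
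$\Omega$, and $Y$ acts on the other sites. The operator $\pi(g)$ is the tensor
product of the same permutation over the sites of $\Omega$. If $\Omega$ has
dimension $d$, then $|\langle\pi(g),\pi(g')\rangle|\le1/d$ for $g\ne g'$.

\item[(F3)] If $\|\Phi X\|=\|X\|$, then $U^{\otimes t}XU^{\dagger\otimes t}$ is the
same for all $U$ in the support, by strict convexity. For a single gate on
$\Omega$ with a universal law, it follows that $X=P_\Omega X=\Phi X$.

\item[(F4)] If $v$ is entangling, then $U(q)\otimes U(q)$ and its conjugate by
$v$ generate $U(q^2)$. The groups $U(q^2)$ on the edges of a connected graph
generate the full unitary group on its vertices \cite{bb}.

\item[(F5)] The vertices of a finite tree can be listed so that consecutive ones
are at distance at most $3$ \cite{kar}.
\end{itemize}

The design property will be checked through the following criterion.

\begin{lem}\label{lem:crit}
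Suppose that $(\Phi-P)X=\sum_j s_j\langle B_j,X\rangle A_j$ for all $X$, with
$s_j\ge0$ and $\sum_j s_j\|A_j\|_\infty\|B_j\|_\infty\le\varepsilon$. Then $U$ is
a $t$-design with relative error $\varepsilon$.
\end{lem}

\begin{proof}
Let $J(\Psi)=\sum_{x,y}\Psi(\ket x\bra y)\otimes\ket x\bra y$ be the Choi matrix.
Then $J(\Phi-P)=D^{-1}\sum_j s_jA_j\otimes\overline{B_j}$ has operator norm at most
$\varepsilon/D$. Both $J(\Phi)$ and $J(P)$ are supported on the span of the
vectorized operators $u^{\otimes t}$, $u\in U(q^n)$. By Schur orthogonality, the
eigenvalues of $J(P)$ on this span are the multiplicities of the irreducible
constituents of $u^{\otimes t}$ divided by their dimensions. They are at least
$1/D$. Hence $(1-\varepsilon)J(P)\le J(\Phi)\le(1+\varepsilon)J(P)$.
\end{proof}

\section{Spectrum of the moment operators}\label{sec:spec}

The following statement will be deduced from Theorem~\ref{thm:main} below.

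\begin{thm}\label{thm:design}
Fix $q,r,t$ and an admissible pair $(\nu_1,\nu_2)$. There is a constant $C$ such
that, for all $n\ge2$ and $0<\varepsilon\le\frac12$, the circuit on any
$r$-connected layout of depth $T\ge C\log(n/\varepsilon)$ is a $t$-design with
relative error $\varepsilon$.
\end{thm}

All constants below depend only on $q,r,t,\nu_1,\nu_2$.

We begin with an auxiliary chain of large local dimension. In dimension $d$, apply
the Gram--Schmidt process to the operators $\pi(g)$, starting with the identity
$g=e$. This gives orthonormal operators $u_g$ with $u_e=1$. By (F2) we can fix an
integer $b\ge1$ such that, whenever $d\ge q^b$, the $\pi(g)$ are linearly
independent and
\begin{equation}\label{eq:close}
\|u_g-\pi(g)\|\le\frac1{5\sqrt{t!}}\qquad(g\in S_t).
\end{equation}
Assume for now that $n\ge2b$. Given an ordering of the sites, cut it into $m\ge2$
consecutive \emph{cells}, each with between $b$ and $2b-1$ sites. The cell sizes
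are fixed once for each $n$. Then $\cA=\cA_1\otimes\dots\otimes\cA_m$.

\begin{defn}
Let $P_k$ be the projection $P_\Omega$ for the union $\Omega$ of cells $k$ and
$k+1$, and let $Q_k=1-P_k$. Put
\[
H=\sum_{k=1}^{m-1}Q_k,\qquad h(X)=\frac{\langle X,HX\rangle}{\|X\|^2}.
\]
The eigenvalues of $H$ are denoted by $\lambda_1\le\lambda_2\le\cdots$.
\end{defn}

The eigenvalues do not depend on the ordering of the sites.

Next comes the change of basis. Complete the $u_g$ to an orthonormal basis
$(u_a)_{a\in I_k}$ of $\cA_k$, where $I_k\supseteq S_t$. Put $\bar a=a$ for
$a\in S_t$, and $\bar a=e$ otherwise. For a word $\bs a=a_1\dots a_m$ with
$a_k\in I_k$, define
\[
w^{\bs a}=\bigotimes_{k=1}^m u_{a_k}\,\pi(\bar a_{k+1}\bar a_{k+2}\cdots\bar a_m).
\]
If $\pi_{<k}(g)$ denotes the permutation $g$ acting on cells $1,\dots,k-1$, this
reads
\begin{equation}\label{eq:rec}
w^{a_1\dots a_k}=\bigl(w^{a_1\dots a_{k-1}}\,\pi_{<k}(\bar a_k)\bigr)\otimes u_{a_k}.
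\end{equation}
Multiplication by a unitary preserves inner products, so by induction the
$w^{\bs a}$ form an orthonormal basis of $\cA$. Let $N_k$ be the projection onto
the words with $a_k\ne e$. The operator $N=\sum_kN_k$ counts the letters different
from $e$. Finally, put $K=4q^{8bt}$, so that $K\ge4|I_k|^2$ for all $k$.

We first record a version of Bonami's inequality \cite{bon,mo} for this basis.

\begin{lem}\label{lem:bonami}
$\|X\|_4^2\le\langle X,K^NX\rangle$ for all $X\in\cA$.
\end{lem}

\begin{proof}
Use induction on the number of cells. By \eqref{eq:rec} we have $X=A+B$, with
\[
A=X_e\otimes1,\qquad B=\sum_{a\ne e}X_a\pi_{<m}(\bar a)\otimes u_a ,
\]
where $X_a$ has the coefficients of the words ending in $a$. Put $\alpha=\|A\|_4$
and $\beta=\|B\|_4$. The partial trace of $B$ over the last cell is zero, so the
terms of $\|A+B\|_4^4$ which are linear in $B$ or $B^\dagger$ vanish. H\"older's
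inequality gives
\[
\|X\|_4^4\le\alpha^4+6\alpha^2\beta^2+4\alpha\beta^3+\beta^4\le(\alpha^2+4\beta^2)^2 .
\]
Since $\|u_a\|_4\le\|u_a\|_\infty\le|I_m|^{1/4}$, we have
$\beta^2\le|I_m|^{3/2}\sum_{a\ne e}\|X_a\|_4^2$. Therefore
$\|X\|_4^2\le\|X_e\|_4^2+K\sum_{a\ne e}\|X_a\|_4^2$, which completes the induction.
\end{proof}

The case $t=2$ shows where this basis comes from. Take cells of equal dimension
$d$, and let $F_k$ swap the two copies of cell $k$. The products
$F_1^{c_1}\cdots F_m^{c_m}$ form the Hadamard basis of the algebra generated by the
$F_k$. As in \cite{as}, index them by partial sums: write $f^{\bs a}$ for the
product with $c_k=a_k+\dots+a_m \bmod 2$. Let $\bs e_k$ be the unit vectors, with
$\bs e_0=0$, and put $\gamma=d/(d^2+1)$. Then
\[
P_kf^{\bs a}=
\begin{cases}
f^{\bs a}&\text{if }a_k=0,\\
\gamma\,\bigl(f^{\bs a+\bs e_{k-1}+\bs e_k}+f^{\bs a+\bs e_k+\bs e_{k+1}}\bigr)&\text{if }a_k=1.
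\end{cases}
\]
These are the shift and annihilation moves $10\to01$ and $11\to00$ of \cite{as},
in both directions. They never increase the number of particles, so $H$ is block
triangular. For $m=3$, in the order $000,001,010,100,011,101,110,111$, its matrix is
\[
\begin{bmatrix}
0&0&0&-\gamma&-\gamma&0&-2\gamma&0\\
0&0&-\gamma&0&0&-\gamma&0&-2\gamma\\
0&0&1&-\gamma&0&0&-\gamma&0\\
0&0&-\gamma&1&0&0&0&-\gamma\\
0&0&0&0&1&-\gamma&0&-\gamma\\
0&0&0&0&-\gamma&1&-\gamma&0\\
0&0&0&0&0&0&2&0\\
0&0&0&0&0&0&0&2
\end{bmatrix}.
\]
The $w^{\bs a}$ are an orthonormalization of the $f^{\bs a}$ which respects the
number of particles, namely
$w^{\bs a}=\prod_{k:a_k=1}(f^{\bs e_k}-d^{-1}f^{\bs e_{k-1}})/\sqrt{1-d^{-2}}$.

For larger $t$ a particle can split. What remains of the triangular form is a
triangular system of inequalities, and this is the central step of the paper.

\begin{prop}\label{prop:tri}
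For all $X\in\cA$ and $1\le k<m$,
\[
\|N_kX\|\le\tfrac54\|Q_kX\|+\tfrac14\|N_{k+1}X\| .
\]
\end{prop}

We postpone the proof and first draw the consequences for the spectrum of $H$.

\begin{lem}\label{lem:chain}
We have $N\le4H+2$ and $H\ge\frac16(1-P)$. Moreover, for $s>0$ and $X\ne0$,
\begin{align}
\sum_{j>t!}e^{-s\lambda_j}&\le\exp\bigl(nKe^{-s/16}\bigr)-1,\label{eq:trace}\\
4h(X)+2&\ge\frac{\log(\|X\|/\|X\|_1)}{\log K}.\label{eq:nash}
\end{align}
\end{lem}

\begin{proof}
Put $E=\langle X,HX\rangle$ and $S=\sum_{k<m}\|N_kX\|^2$. Squaring
Proposition~\ref{prop:tri} and summing over $k$ gives
$S\le\frac{25}8E+\frac18(S+\|X\|^2)$, that is,
\begin{equation}\label{eq:S}
S\le\tfrac{25}7E+\tfrac17\|X\|^2 .
\end{equation}
Adding $\|N_mX\|^2\le\|X\|^2$ proves $N\le4H+2$.

Suppose that $X$ is orthogonal to the $t!$ vectors $w^{e\dots eg}$, $g\in S_t$.
Each word in $X$ then has $a_k\ne e$ for some $k<m$, or has $a_m\notin S_t$. The
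words of the second kind are orthogonal to the range of $P_{m-1}$. So
$\|X\|^2\le S+\|Q_{m-1}X\|^2$, and \eqref{eq:S} gives $E\ge\frac3{16}\|X\|^2$. By
the min--max principle, $\lambda_{t!+1}\ge\frac16$. The range of $P$ has dimension
$t!$ and lies in the kernel of $H$. Hence $H\ge\frac16(1-P)$.

Let $n_1\le n_2\le\cdots$ be the eigenvalues of $N$. For $j>t!$ we have
$n_j\le4\lambda_j+2\le16\lambda_j$. Since $n_1=0$, the sum in \eqref{eq:trace} is at
most
\[
\sum_{j\ge2}e^{-sn_j/16}=\prod_{k=1}^m\bigl(1+(|I_k|-1)e^{-s/16}\bigr)-1,
\]
and \eqref{eq:trace} follows.

Lemma~\ref{lem:bonami} says that $K^{-N/2}$ is a contraction from $\|\cdot\|_2$ to
$\|\cdot\|_4$. It is self-adjoint, so duality and H\"older's inequality give
\[
\langle X,K^{-N}X\rangle\le\|X\|_{4/3}^2\le\|X\|_1\|X\| .
\]
By Jensen's inequality the left side is at least $\|X\|^2K^{-x}$, where
$x=\langle X,NX\rangle/\|X\|^2\le4h(X)+2$. This is \eqref{eq:nash}.
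\end{proof}

We now return to the circuit. A \emph{block} is a segment
$R_{s+r}V_{s+r}\cdots V_{s+1}R_s$. The next lemma says that a block damps an
operator exponentially in the energy of its image. Its proof adapts the pyramid
decomposition of the detectability lemma \cite{aalv}. Ordering the sites along a
spanning tree is a device also used in \cite{shh}.

\begin{lem}\label{lem:block}
There is a constant $\kappa>0$ with the following property. For every block, with
moment operator $\Phi$, the sites can be ordered so that
\[
\|\Phi X\|\le e^{-\kappa\,h(\Phi X)}\,\|X\|\qquad\text{whenever }\Phi X\ne0 .
\]
\end{lem}

\begin{proof}
The two-site gates of the block form a connected graph $G$ of degree at most $r$.
Order the sites by applying (F5) to a spanning tree of $G$.

Fix $k<m$. Join consecutive sites of cells $k$ and $k+1$ by their paths in the
tree. These paths form a connected subgraph with at most $12b$ vertices. Choose
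one gate of the block on each of its edges. Let $\Lambda_k$ be the smallest set of
gates which contains the chosen ones and, with any gate, contains all later gates
of the block sharing a site with it. In case (B), add to $\Lambda_k$ the two
single-site gates immediately preceding each of its two-site gates. The set is
still closed under passing to later gates.

Let $\Omega_k$ be the support of $\Lambda_k$, and let $\Phi_k$ be the moment operator
of the gates in $\Lambda_k$ alone. The set $\Omega_k$ contains cells $k$ and $k+1$,
and the two-site gates of $\Lambda_k$ connect it. It has at most $12b\cdot2^r$
sites, all within distance $12b+r$ in $G$ of the first site of cell $k$.

We claim that $\|\Phi_kX\|=\|X\|$ implies $X=P_{\Omega_k}X$. Apply the gates of
$\Lambda_k$ in order. Each step must preserve the norm.

In case (A), (F3) shows that each two-site gate finds its input invariant under
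all unitaries on its pair, and leaves it unchanged. Each single-site gate of
$\Lambda_k$ follows a two-site gate of $\Lambda_k$ on the same site, so it changes
nothing either.

In case (B), (F3) shows that each single-site gate finds its input invariant under
all unitaries on its site, and leaves it unchanged. Consider a two-site gate of
$\Lambda_k$ on a pair $f$, and let $Y,Y'$ be the operators before and after its
layer. Both are invariant under $U(q)\otimes U(q)$ on $f$, because the single-site
gates on both sides belong to $\Lambda_k$. By (F3), $Y'$ is the conjugate of $Y$ by
any realization of the layer. Choose a realization which is entangling on $f$.
Then (F4) shows that $Y$ is invariant under $U(q^2)$ on $f$. This holds for every
gate of $\Lambda_k$ in the layer, so $Y'=Y$.

In both cases the operator never changes, and it is invariant under $U(q^2)$ on
every pair occurring in $\Lambda_k$. The claim follows from (F4).

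Up to relabelling there are only finitely many possible sets $\Lambda_k$, and each
acts on a bounded number of sites. By the claim, there is a constant $\eta>0$ such
that $\Phi_k$ has norm at most $e^{-\eta}$ on the kernel of $P_{\Omega_k}$. The
operator $e^{\eta Q_k}$ preserves this kernel and has norm at most $e^\eta$. On the
range of $P_{\Omega_k}$ both operators are the identity. Hence $e^{\eta Q_k}\Phi_k$
is a contraction for $\|\cdot\|$.

Since $G$ has bounded degree, each $\Omega_k$ meets a bounded number of the others.
So the indices $k$ split into a bounded number $\chi$ of classes, with disjoint
supports inside each class. Fix a class $\mathcal C$. Its gates can be moved to
the end of the block, because each $\Lambda_k$ is closed under passing to later
gates. Thus $\Phi=\bigl(\prod_{k\in\mathcal C}\Phi_k\bigr)\Phi'$ with $\Phi'$ a
contraction. With $H_{\mathcal C}=\sum_{k\in\mathcal C}Q_k$ and $Y=\Phi X$, Jensen's
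inequality now gives
\[
\|X\|\ge\|e^{\eta H_{\mathcal C}}Y\|\ge
\|Y\|\exp\bigl(\eta\langle Y,H_{\mathcal C}Y\rangle/\|Y\|^2\bigr).
\]
Take the geometric mean over the classes, and put $\kappa=\eta/\chi$.
\end{proof}

Together, Lemmas~\ref{lem:chain} and~\ref{lem:block} give our main estimate. Its
second part follows the scheme by which logarithmic Sobolev inequalities bound
mixing times \cite{dsc}.

\begin{thm}\label{thm:main}
Let $n\ge2b$, and let $\Phi$ be the moment operator of a segment of the circuit
containing $k\ge1$ disjoint blocks. With $c=\kappa/(4\log K)$,
\begin{align}
\|\Phi-P\|_{(1)}&\le\exp\bigl(nKe^{-\kappa k/16}\bigr)-1,\label{eq:nuc}\\
\|\Phi X\|&\le K^2\exp\bigl((1+c)^{-k}\,nt\log q\bigr)\,\|X\|_1
\qquad(X\in\cA).\label{eq:smooth}
\end{align}
\end{thm}

\begin{proof}
Let $\Psi$ be the moment operator of one block, and let $s_1\ge s_2\ge\cdots$ be the
singular values of $\Psi-P$. Suppose that $s_j>0$. The first $j$ left singular
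vectors span a subspace of $\ker P$. By the min--max principle it contains some
$Y\ne0$ with $h(Y)\ge\lambda_{t!+j}$. We can write $Y=\Psi X$ with
$\|X\|\le\|Y\|/s_j$. Lemma~\ref{lem:block} then gives
\[
s_j\le e^{-\kappa\lambda_{t!+j}} .
\]
By (F1), $\Phi-P$ is a product of the $k$ factors $\Psi_i-P$ belonging to the
blocks, with contractions between them. H\"older's inequality for singular values
yields
\[
\|\Phi-P\|_{(1)}\le\prod_{i=1}^k\|\Psi_i-P\|_{(k)}\le\sum_{j>t!}e^{-\kappa k\lambda_j},
\]
and \eqref{eq:nuc} follows from \eqref{eq:trace}.

For \eqref{eq:smooth}, let $\|X\|_1=1$ and assume $\Phi X\ne0$. Let $X_0=X$, let
$X_i$ be the operator after the $i$-th block, and put $\ell_i=\log\|X_i\|$. By (F1)
we have $\|X_i\|_1\le1$. Apply Lemma~\ref{lem:block} and \eqref{eq:nash}, both with
the ordering that belongs to the $i$-th block:
\[
\ell_{i-1}-\ell_i\ge\kappa\,h(X_i)\ge c\,(\ell_i-2\log K).
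\]
Thus $\ell_i-2\log K\le(\ell_{i-1}-2\log K)/(1+c)$. Since
$\ell_0\le\frac12\log D\le nt\log q$, iteration gives \eqref{eq:smooth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:design}]
Suppose first that $n\ge2b$. If $T\ge3k(r+1)$, the circuit splits into three
segments, each containing $k$ disjoint blocks. Write $\Phi=\Phi'''\Phi''\Phi'$
accordingly. The adjoint of $\Phi'''$ is the moment operator of the reversed segment
with inverted gates. After decreasing $\kappa$ if necessary,
Theorem~\ref{thm:main} applies to it as well.

Take $k=\lceil C'\log(n/\varepsilon)\rceil$ with $C'$ large. By \eqref{eq:smooth} and
duality,
\[
\|\Phi'''Y\|_\infty\le eK^2\|Y\|,\qquad \|\Phi'^\dagger Y\|_\infty\le eK^2\|Y\|
\qquad(Y\in\cA).
\]
By \eqref{eq:nuc} there is a singular value decomposition
$(\Phi''-P)X=\sum_js_j\langle Z_j,X\rangle Y_j$ with $\|Y_j\|=\|Z_j\|=1$ and
$\sum_js_j\le\varepsilon/(eK^2)^2$. Therefore
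\[
(\Phi-P)X=\Phi'''(\Phi''-P)\Phi'X=\sum_js_j\langle\Phi'^\dagger Z_j,X\rangle\,\Phi'''Y_j ,
\]
and Lemma~\ref{lem:crit} applies.

If $n<2b$, repeat the claim in the proof of Lemma~\ref{lem:block}, choosing all
two-site gates of the block at the start. There are finitely many possible blocks,
so each of them has norm at most $e^{-\eta}$ on $\ker P$, for some constant
$\eta>0$. The dimension $D$ is bounded, so Lemma~\ref{lem:crit} applies after
$O(\log(1/\varepsilon))$ blocks.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tri}]
We undo the change of basis one cell at a time. Define a unitary $W_j$ on $\cA$ by
\[
W_j(Y\otimes u_a\otimes Z)=Y\pi_{<j}(\bar a)^{-1}\otimes u_a\otimes Z ,
\]
where $u_a$ sits in cell $j$. By \eqref{eq:rec},
\[
W_{k+1}\cdots W_m\,w^{\bs a}=w^{a_1\dots a_k}\otimes u_{a_{k+1}}\otimes\dots\otimes u_{a_m}.
\]
Let $p_j$ be the projection onto the operators which are the identity on cell $j$,
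and put $X'=W_{k+2}\cdots W_mX$ (so $X'=X$ if $k=m-1$). Then
\[
\|N_{k+1}X\|=\|(1-p_{k+1})X'\|,\qquad \|N_kX\|=\|(1-p_k)W_{k+1}X'\| .
\]
For $j\ge k+2$, the operator $W_j$ applies the same permutation to cells $k$ and
$k+1$, so it commutes with $P_k$. Hence $\|Q_kX'\|=\|Q_kX\|$.

By (F2) we can write $P_kX'=\sum_gY_g\otimes\pi(g)\otimes\pi(g)$. Here the last two
factors sit in cells $k$ and $k+1$, and $Y_g$ acts on the other cells. Decompose
this as
\[
P_kX'=Y_e\otimes1\otimes1+Z+Z',\qquad Z=\sum_{g\ne e}Y_g\otimes\pi(g)\otimes u_g .
\]
The terms of $Z$ are orthogonal, so $\|Z\|^2=\sum_{g\ne e}\|Y_g\|^2$. By
\eqref{eq:close} and the Cauchy--Schwarz inequality, $\|Z'\|\le\frac15\|Z\|$.

Now $W_{k+1}$ turns the factor $\pi(g)\otimes u_g$ into $1\otimes u_g$. So
$(1-p_k)W_{k+1}$ annihilates both $Y_e\otimes1\otimes1$ and $Z$, and
\[
\|N_kX\|\le\|Q_kX\|+\tfrac15\|Z\| .
\]
On the other hand, $1-p_{k+1}$ annihilates $Y_e\otimes1\otimes1$ and fixes $Z$. So
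\[
\tfrac45\|Z\|\le\|(1-p_{k+1})P_kX'\|\le\|N_{k+1}X\|+\|Q_kX\| .
\]
Eliminating $\|Z\|$ between the last two inequalities proves the proposition.
\end{proof}

We end with two specializations. Evaluating the design inequality on $t$ copies of
a pure state gives the moments of the output probabilities.

\begin{cor}\label{cor:moments}
Under the hypotheses of Theorem~\ref{thm:design}, for all unit vectors $\phi,\psi$,
\[
1-\varepsilon\le\binom{q^n+t-1}{t}\,\EE\,|\bra\phi U\ket\psi|^{2t}\le1+\varepsilon .
\]
\end{cor}

\begin{cor}\label{cor:syc}
Place $n$ qubits on a connected region of the square lattice, and cycle through a
fixed pattern of matchings covering its edges. Apply one fixed entangling gate on
the matched pairs, and independent uniform gates from
$\{\sqrt X,\sqrt Y,\sqrt W\}$ between the layers. For every fixed $t$, depth
$O(\log(n/\varepsilon))$ gives a $t$-design with relative error $\varepsilon$. In
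particular, at such a depth
\[
\EE\sum_{x\in\{0,1\}^n}|\bra xU\ket{0\dots0}|^4\le\frac{2(1+\varepsilon)}{2^n+1}.
\]
\end{cor}

\section{Concluding remarks}

On layouts that connect within a bounded number of layers, the choice of an
admissible gate set affects the logarithmic bound on the design depth only through
its constant. The order $\log n$ cannot be lowered in
Theorem~\ref{thm:design}, since for $t\ge2$ it is necessary for Haar gates
\cite{dhb}. For these layouts, Corollary~\ref{cor:moments} with $t=2$ gives the
anticoncentration bound conjectured in \cite{dhb} without its assumption on the
gates.

The gate set enters only through Lemma~\ref{lem:block}, and universality enters
only through (F3) for the given $t$. So it is enough that the elements $u^{-1}v$
generate a group whose $t$-th tensor power has the same commutant as that of the
unitary group. For $t\le3$ this includes qubit gate sets which generate the
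Clifford group and contain the identity.

The theorem has three limitations. The constant $\eta$ comes from a finiteness
argument, so we obtain no useful dependence of $C$ on $t$. The bound on $r$ is
needed to keep the sets $\Lambda_k$ small. Finally, the gates must be independent.
The experiment of \cite{arute} forbids repeating a single-qubit gate in consecutive
layers, and that rule is not covered by Corollary~\ref{cor:syc}.

\end{document}
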